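# The singular set of the blow-up surface for the subconformal wave equation has locally finite $(N-1)$-dimensional measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an arbitrary blow-up solution of the focusing wave equation with subconformal power nonlinearity in dimension $N\ge2$. We prove that, outside a closed rectifiable set of locally finite $(N-1)$-dimensional Hausdorff measure, the blow-up surface is $C^1$ and spacelike and the solution has the ODE profile. In particular, the set of characteristic points has locally finite $(N-1)$-dimensional measure, as proposed by Merle and Zaag. No symmetry, sign or smallness assumption is made, and no classification of self-similar solutions is needed.

## 1. Introduction

Consider
$$\partial_t^2u-\Delta u=f(u):=|u|^{p-1}u,\qquad N\ge2,\quad 1<p<\frac{N+3}{N-1},\tag{1.1}$$
with real data in $H^1_{\rm loc,u}\times L^2_{\rm loc,u}(\mathbb R^N)$. Put
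$$a=\frac2{p-1},\qquad \alpha=a-\frac{N-1}2>0,\qquad \kappa_0=(a(a+1))^{1/(p-1)}.$$

A blow-up solution has a maximal domain $D=\{0\le t<T(x)\}$, where $T$ is finite and 1-Lipschitz. Its graph $\Gamma$ is the blow-up surface. A point $x_0$ is *non-characteristic* if $T(x)\ge T(x_0)-\delta_*|x-x_0|$ near $x_0$ for some $\delta_*\in(0,1)$. The remaining points form the characteristic set $\mathcal S$.

Let $w(y,s)=(T(x_0)-t)^au(t,x)$, with $y=\frac{x-x_0}{T(x_0)-t}$ and $s=-\log(T(x_0)-t)$. Following [MZ15], let $\mathcal R_0$ be the set of non-characteristic points with the ODE profile. This means that, for some $|\mathbf d|<1$,
$$(w,\partial_sw)\to\Big(\pm\kappa_0\frac{(1-|\mathbf d|^2)^{a/2}}{(1+\mathbf d\cdot y)^a},\,0\Big)$$
in the norm whose square is $\int_{|y|<1}(w^2+|\nabla w|^2-(y\cdot\nabla w)^2+(\partial_sw)^2)(1-|y|^2)^\alpha dy$.

### Known results

For $N=1$, Merle and Zaag proved that $\mathbb R\setminus\mathcal S=\mathcal R_0$, that $\mathcal S$ is locally finite, and that the solution splits into at least two solitons at each point of $\mathcal S$ [MZ07, MZ08, MZ12a, MZ12b]. This extends to radial solutions away from the origin [MZ11].

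For $N\ge2$ without symmetry, they obtained the blow-up rate [MZ03, MZ05], and showed that $\mathcal R_0$ is open and that $T$ is $C^1$ on it [MZ15, MZ16]. Caffarelli and Friedman [CF] proved $C^1$ regularity for $N\le3$ under sign and monotonicity conditions on the data. Solutions with a prescribed smooth spacelike blow-up surface are constructed in [CMZ, KL], and their stability is studied in [KL]. See [Za] for a recent survey.

For a general solution, it was not known whether $\mathcal R_0$ is nonempty [MZ15, remark after Theorem 1], nor, to our knowledge, whether $\mathcal S$ can have interior points. In [MZ12b], Merle and Zaag propose a bound on $\mathcal H^{N-1}(\mathcal S)$ as the higher-dimensional form of their theorem, in analogy with Velázquez's result for the heat equation [Ve]. They name the classification of self-similar solutions as the main obstruction.

### The result

Write $\langle(t,x),(t',x')\rangle=tt'-x\cdot x'$. Let $\mathbb H=\{\langle z,z\rangle=1,\ z_0>0\}$ be hyperbolic space, with distance $d$ and origin $o=(1,0)$. For $P\in\overline D$ and $z,\zeta\in\mathbb H$ put
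$$v_P(\sigma,z)=e^{-a\sigma}u(P-e^{-\sigma}z),\qquad Q_\zeta(z)=\kappa_0\langle z,\zeta\rangle^{-a},\qquad Q=Q_o.$$
Here $u$ is extended to $t<0$ as in Section 2. The $Q_\zeta$ are the ODE profiles in these coordinates.

**Theorem.** *Let $u$ be any blow-up solution of (1.1), and let $\Sigma_0=\mathbb R^N\setminus\mathcal R_0$, a closed set containing $\mathcal S$.*

**(a)** *$\Sigma_0$ is countably $(N-1)$-rectifiable, and its intersection with every compact set has finite $\mathcal H^{N-1}$ measure.*

**(b)** *$\Sigma_0\setminus\mathcal S$ has Hausdorff dimension at most $N-2$.*

**(c)** *$\Gamma$ contains no null segment: $|T(x)-T(x')|<|x-x'|$ for $x\ne x'$.*

**(d)** *For $\mathcal H^{N-1}$-almost every $x_0\in\Sigma_0$, with $P=(T(x_0),x_0)$, there are an integer $k\ge2$, a geodesic $\gamma\subset\mathbb H$, and points $\zeta_i(\sigma)\in\gamma$ with mutual distances tending to infinity, such that*
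$$v_P(\sigma)-\sum_{i=1}^k\pm Q_{\zeta_i(\sigma)}\to0\quad\text{in }L^2\cap L^{p+1}(\mathbb H)\text{ as }\sigma\to\infty.$$

The exponent $N-1$ is optimal, since a one-dimensional solution with a characteristic point [MZ12a] is also a solution in dimension $N$.

Part (b) conflicts with one published assertion. The pyramid solution of [MZ18] is odd across the bisectrices of $\mathbb R^2$, and the points of the bisectrices near the origin are stated there to be non-characteristic, with a two-dimensional stationary profile. Section 8 gives a short independent proof that no such odd profile exists. We do not use [MZ18].

### Method

The function $v_P$ solves a damped Klein–Gordon equation on $\mathbb H$. Its solitons drift by at most $C\sqrt\sigma$, so Lorentz boosts distort lengths by at most $e^{C\sqrt\sigma}$ at scale $e^{-\sigma}$ (Section 2). This permits a stratification in the spirit of Cheeger and Naber [CN], with balls adapted to the solitons, which gives the dimension bounds (Sections 3–5).

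Finiteness of the measure needs two more steps. Off a set of smaller dimension, $u$ is exponentially close to being invariant in $N-1$ directions (Section 6). Such points meet each transversal slice a bounded number of times (Section 7).

We use the following standard facts from the local Cauchy theory: finite speed of propagation, local conservation of energy and momentum, and existence in the whole cone over a bounded ball for data small in $H^1\times L^2$.

**Conventions.** Fix $R\ge1$. All vertices $P,P'$ lie in $\mathcal P=\overline D\cap\{|x|\le R+1\}$. Constants $c,C>0$ may depend on $N,p,u,R$. Since $R$ is arbitrary, qualitative conclusions hold on all of $\Gamma$. For $\zeta\in\mathbb H$ let
$$|V|_\zeta^2=2\langle V,\zeta\rangle^2-\langle V,V\rangle.$$
Thus $|V|_\zeta=|\Lambda^{-1}V|$ for any Lorentz map with $\Lambda o=\zeta$, and $|V|_\zeta\le e^{d(\zeta,\zeta')}|V|_{\zeta'}$.

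## 2. The equation on hyperbolic space

### 2.1 Energy and uniform bounds

For $t<0$, define $u$ to be the free wave with the same Cauchy data, multiplied by a cutoff in $t$ equal to $1$ for $t\ge-1$ and to $0$ for $t\le-2$. Then $\Box u=1_{t>0}f(u)+g$ with $g\in L^2_{\rm loc}$.

The function $v=v_P$ vanishes for $\sigma\le-C$ and has compact support on bounded $\sigma$-intervals. By continuity of translations, $P\mapsto v_P$ is continuous into $H^1(I\times\mathbb H)$ for bounded $I$. With $\tau=e^{-\sigma}$ and $G_1=\tau^{a+2}g$,
$$\mathcal Dv:=\partial_\sigma^2v+2\alpha\partial_\sigma v-\Delta_{\mathbb H}v+\mu v=1_{t>0}f(v)+G_1,\qquad \mu=\alpha^2-\tfrac{(N-1)^2}4.$$
Since $-\Delta_{\mathbb H}+\mu\ge\alpha^2$, the norm $\|v\|_*^2=\int(|\nabla v|^2+\mu v^2)$ is equivalent to the $H^1(\mathbb H)$ norm.

If $dY$ is Lebesgue measure in spacetime, then
$$|v|^{p+1}d\sigma dz=\tau^{2\alpha}|u|^{p+1}dY,\qquad v^2d\sigma dz=\tau^{2\alpha-2}u^2dY,\qquad G_1^2d\sigma dz=\tau^{2\alpha+2}g^2dY.\tag{2.1}$$
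Let $\mathcal Y(I)=(L^2+L^{(p+1)/p})(I\times\mathbb H)$. By (2.1),
$$\mathcal Dv=f(v)+G,\qquad \|G\|_{\mathcal Y([\sigma,\infty))}\le Ce^{-c\sigma}.\tag{2.2}$$

The following is a hyperboloidal version of the Antonini–Merle functional [AM]:
$$E=\tfrac12\|\partial_\sigma v\|_2^2+\tfrac12\|v\|_*^2-\tfrac1{p+1}\int1_{t>0}|v|^{p+1},\qquad \mathcal E_P(\sigma)=E(\sigma)+\tfrac1{4\alpha}\int_\sigma^\infty\|G_1\|_2^2.$$
The region $\{t>0\}\subset\mathbb H$ grows with $\sigma$. Multiplying the equation by $\partial_\sigma v$ therefore gives, in distributions,
$$\mathcal E_P'\le-\alpha\|\partial_\sigma v\|_2^2.\tag{2.3}$$
We take the right-continuous representative of $\mathcal E_P$ and set $\Theta(P)=\lim_{\sigma\to\infty}\mathcal E_P(\sigma)$. The averages $\int_\sigma^{\sigma+1}\mathcal E_P$ are continuous in $P$, so $\Theta$ is upper semicontinuous.

**Lemma 2.1.** *For all $P\in\mathcal P$ and all $\sigma$,*
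$$0\le\mathcal E_P\le C,\qquad \int_{\mathbb R}\|\partial_\sigma v_P\|_2^2\le C,\qquad \|v_P(\sigma)\|_*+\|\partial_\sigma v_P(\sigma)\|_2\le C.$$

*Proof.* We adapt [AM, MZ03]. The upper bound on $\mathcal E_P$ holds because $v=0$ initially. If $P\in D$, then $\int_\sigma^\infty\!\int|v|^{p+1}\to0$ by (2.1), so $\mathcal E_P\ge0$. By continuity this extends to $P\in\Gamma$. Now (2.3) bounds the dissipation.

Multiplication by $v$ gives
$$(\partial_\sigma^2+2\alpha\partial_\sigma)\tfrac12\|v\|_2^2=\tfrac{p+3}2\|\partial_\sigma v\|_2^2+\tfrac{p-1}2\|v\|_*^2-(p+1)E+\int G_1v.$$
Integrate against $\chi(\sigma)^2$, where $\chi$ is a cutoff at unit scale. The left side is at most $C\int\chi\|v\|_2\|\partial_\sigma v\|_2$. Hence $\|v\|_*^2$ has bounded integral on unit intervals. Since $E\ge-C$, so does $\|v\|_{p+1}^{p+1}$.

The derivative of $\int|v|^{(p+3)/2}$ is bounded by $C\|\partial_\sigma v\|_2\|v\|_{p+1}^{(p+1)/2}$. Thus $\|v(\sigma)\|_{(p+3)/2}\le C$ for all $\sigma$. Because $N(p-1)<p+3$, the Hölder and Sobolev inequalities give $\int|v|^{p+1}\le C\|v\|_*^{b}$ for some $b<2$. The upper bound on $E$ concludes the proof. ∎

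### 2.2 Linear estimates

Write $\|\varphi\|_\sigma$ for the norm of $(\varphi,\partial_\sigma\varphi)(\sigma)$ in $H^{1/2}\times H^{-1/2}(\mathbb H)$. For $|I|\le1$,
$$\sup_{\sigma\in I}\|\varphi\|_\sigma+\|\varphi\|_{L^{p+1}(I\times\mathbb H)}\le C\big(\|\varphi\|_{\inf I}+\|\mathcal D\varphi\|_{\mathcal Y(I)}\big).$$
This is the local Strichartz estimate with exponent $\frac{2(N+1)}{N-1}>p+1$ for the shifted wave equation satisfied by $e^{\alpha\sigma}\varphi$ [APV, SS], interpolated with the $L^2$ estimate. By the spectral theorem, solutions of $\mathcal D\varphi=0$ decay like $(1+\sigma)e^{-\alpha\sigma}$.

Let $r=\frac{p+1}{p-1}$, and let $\mathcal D\varphi=q\varphi+F$ with $\sup_\sigma\|q(\sigma)\|_r\le C$. Hölder's inequality and Duhamel's formula give the following.

* **(L1)** $\|\varphi\|_{\sigma+b}\le Ce^{C_1b}(\|\varphi\|_\sigma+\|F\|_{\mathcal Y([\sigma,\sigma+b])})$ for $b\ge0$, with a constant $C_1\ge1$.
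* **(L2)** On intervals of fixed length, the solution operator is Lipschitz in $q\in L^\infty_\sigma L^r_z$.
* **(L3)** There is $\varepsilon_1>0$ such that, if $\sup_\sigma\|q(\sigma)\|_r\le\varepsilon_1$, then for $\sigma'\le\sigma$
$$\|\varphi\|_\sigma\le Ce^{-c(\sigma-\sigma')}\|\varphi\|_{\sigma'}+C\sup_{\sigma'\le j\le\sigma}e^{-c(\sigma-j)}\|F\|_{\mathcal Y([j,\min(j+1,\sigma)])}.$$

### 2.3 Concentration sets

Let $m_P(\sigma,\zeta)=\|v_P(\sigma)\|_{L^2(B(\zeta,1))}$. This is uniformly Lipschitz in $\sigma$. Interpolating between $L^2$ and $H^1$ on balls of radius $1/2$ and summing gives
$$\int_{\{m_P(\sigma,\cdot)<\eta\}}|v_P(\sigma)|^{p+1}\le C\eta^c.\tag{2.4}$$
Fix $\eta_0>0$ so small that $\||v_P|^{p-1}1_{m_P<2\eta_0}\|_r\le\varepsilon_1/(4p)$.

**Lemma 2.2.** *For each $\eta>0$ there is $b(\eta)\ge1$ with the following property. If $\sigma\ge b(\eta)$ and $m_P(\sigma,\zeta)\ge\eta$, then $m_P\ge2\eta_0$ somewhere in $[\sigma-b(\eta),\sigma]\times B(\zeta,b(\eta)+1)$.*

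*Proof.* Suppose that $m_P<2\eta_0$ on this set, with $b$ in place of $b(\eta)$. By finite speed of propagation, $v(\sigma)$ agrees on $B(\zeta,1)$ with the solution of $\mathcal D\varphi=|v|^{p-1}1_{m_P<2\eta_0}\varphi+G$ having the same data at time $\sigma-b$. By (L3), $\eta\le Ce^{-cb}$. This is false for large $b$. ∎

Put $b_0=b(\eta_0)$ and
$$Z_P(\sigma)=\{\zeta:\ m_P(\sigma',\zeta)\ge\eta_0\text{ for some }\sigma'\in[\sigma-b_0,\sigma]\}.$$
By Lemma 2.1, $Z_P(\sigma)$ is covered by $C$ unit balls.

**Lemma 2.3 (slow drift).** *For $b_0\le\sigma'\le\sigma$, every point of $Z_P(\sigma)$ is within $C(1+\sqrt{\sigma-\sigma'})$ of $Z_P(\sigma')$. In particular, $Z_P(\sigma)\subset B(o,C_0\sqrt\sigma)$ for $\sigma\ge1$.*

*Proof.* From a point where $m_P\ge\eta_0$, jump backwards by Lemma 2.2 to a point where $m_P\ge2\eta_0$. Then keep the position fixed and decrease time until $m_P=\eta_0$. Repeat until time $\sigma'$ is reached or passed. The final position is in $Z_P(\sigma')$.

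Each jump moves a bounded distance. Each completed waiting period contributes at least $\eta_0$ to $\int_{\sigma'}^\sigma\|\partial_\sigma v\|_2\le C\sqrt{\sigma-\sigma'}$. This bounds the number of jumps. The last statement follows because $v$ has bounded support for $\sigma\le b_0$. ∎

**Lemma 2.4 (two vertices).** *Let $V=P'-P$.*

(i) *If $m_P(\sigma,\zeta)\ge\eta$ and $e^{2\sigma}|\langle V,V\rangle|\le1$, then $e^\sigma\langle V,\zeta\rangle\le C(\eta)$.*

(ii) *For each $B$ there are $b_B,C_B$ such that, for large $\sigma$, if $\zeta\in Z_{P'}(\sigma)$ and $e^\sigma|V|_\zeta\le B$, then $d(\zeta,Z_P(\sigma-b_B))\le C_B$.*

*Proof.* (i) Let $A=e^\sigma\langle V,\zeta\rangle$ be large. The integral of $|v_P|^{p+1}$ over $[\sigma-1,\sigma+1]\times B(\zeta,1)$ is at least $c(\eta)$. The corresponding points $P-\tau z$ lie in the past cone of $P'$, at proper time $\tau'$ given by
$$\tau'^2=\tau^2+2\tau\langle V,z\rangle+\langle V,V\rangle\asymp A\tau^2.$$
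They therefore occupy a time interval of bounded length for $v_{P'}$. By (2.1) and Lemma 2.1 for $P'$, we get $A^\alpha c(\eta)\le C$.

(ii) Go back a time depending only on $B$, using Lemma 2.3. We find $(\sigma',\zeta')$ with $m_{P'}(\sigma',\zeta')\ge\eta_0$ and with $e^{\sigma'}|V|_{\zeta'}$ as small as we wish. The unit box about $(\sigma',\zeta')$ for $P'$ then lies, in spacetime, inside the box of size 2 for $P$. By (2.1), $m_P\ge c$ at a point of that box. Apply Lemmas 2.2 and 2.3 to $P$. ∎

## 3. Solitons and quiet times

A *soliton* is a nonzero $\Phi\in H^1(\mathbb H)$ with $(-\Delta+\mu)\Phi=f(\Phi)$. By elliptic regularity it is $C^2$ and tends to $0$ at infinity [BS, Theorem 4.1]. It defines a solution $U_\Phi(-\tau z)=\tau^{-a}\Phi(z)$ in the open past cone $\mathcal C$ of the origin. Its *spine* is
$$\operatorname{Sp}\Phi=\{V\in\mathbb R^{1+N}:V\cdot\nabla U_\Phi=0\}.$$
Put $J(\Phi)=\frac12\|\Phi\|_*^2-\frac1{p+1}\int|\Phi|^{p+1}$ and $E_0=J(Q)>0$.

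**Lemma 3.1.** (i) *Every soliton has $J(\Phi)\ge E_0$.*

(ii) *Every nonzero vector of $\operatorname{Sp}\Phi$ is spacelike. If $\dim\operatorname{Sp}\Phi\ge N-1$, then $\Phi=\pm Q_\zeta$ for some $\zeta$, and $\operatorname{Sp}\Phi=\zeta^\perp$.*

(iii) *The operator $-\Delta+\mu-pQ^{p-1}$ has essential spectrum $[\alpha^2,\infty)$ and a single negative eigenvalue, $-(1+2\alpha)$. Its kernel is spanned by the derivatives of $Q_\zeta$ in $\zeta$ at $o$.*

*Proof.* (i) In the upper half-space model write $v=x_N^ah$. Then
$$\|v\|_*^2=\int|\nabla h|^2x_N^{2\alpha+1}dx,\qquad \int|v|^{p+1}=\int|h|^{p+1}x_N^{2\alpha+1}dx.$$
The weighted dimension is $n=N+2\alpha+1=2a+2$, and $p+1=\frac{2n}{n-2}$. By [CR, Theorem 1.3], the best constant in the corresponding Sobolev inequality is attained by $h=(1+|x|^2)^{-a}$, which corresponds to a multiple of $Q$. Since solitons satisfy $\|\Phi\|_*^2=\int|\Phi|^{p+1}$, (i) follows.

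(ii) We have $|U_\Phi|\le C\tau^{-a}$, and $\tau\to\infty$ along every past causal ray in $\mathcal C$. So invariance in a causal direction forces $\Phi=0$.

If the spine has dimension at least $N-1$, then after a Lorentz transformation $U_\Phi$ depends only on $(t,x_1)$. The restriction of $\Phi$ to the corresponding geodesic solves $\Phi''=a^2\Phi-f(\Phi)$ and vanishes at both ends. Hence it equals $\pm\kappa_0\cosh^{-a}(\cdot-\xi_0)$, which gives the claim.

(iii) The potential vanishes at infinity, which gives the essential spectrum. Write $z=(z_0,z')$ and $v=z_0^{-a}w(z'/z_0)$. The quadratic form becomes that of $-\mathcal L-2(a+1)$ on the unit ball with weight $(1-|y|^2)^\alpha$, where
$$\mathcal L=(\delta_{ij}-y_iy_j)\partial_i\partial_j-(2a+2)y\cdot\nabla.$$
The operator $-\mathcal L$ has eigenvalue $j(j+2a+1)$ on the orthogonal polynomials of degree $j$. Thus the form has index $1$ and nullity $N$. Time translation of the ODE solution gives the eigenfunction $z_0^{-a-1}$ with eigenvalue $-(1+2\alpha)$. ∎

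Call $\sigma$ *$\delta$-quiet* for $P$ if $\sigma\ge2/\delta$ and
$$\int_{\sigma-1/\delta}^{\sigma+1/\delta}\|\partial_\sigma v_P\|_2\le\delta.$$
By Cauchy–Schwarz and Lemma 2.1, **the times $\sigma\ge0$ that are not $\delta$-quiet are covered by $M(\delta)$ unit intervals**, with $M(\delta)$ independent of $P$. A sequence $(P_n,\sigma_n)$ is *quiet* if $\sigma_n$ is $\delta_n$-quiet for $P_n$ and $\delta_n\to0$.

The next lemma is the usual decomposition for damped equations; compare [Fe].

**Lemma 3.2.** *After extraction, a quiet sequence has $k\ge0$ solitons $\Phi_i$ and Lorentz maps $\Lambda_{i,n}$, whose centres $\zeta_{i,n}=\Lambda_{i,n}o$ diverge from one another, with the following properties for every $b>0$.*

(i) *$v_{P_n}-\sum_i\Phi_i\circ\Lambda_{i,n}^{-1}\to0$ in $H^1((\sigma_n-b,\sigma_n+b)\times\mathbb H)$, and $\mathcal E_{P_n}\to\sum_iJ(\Phi_i)$ uniformly on this interval.*

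(ii) *For large $n$ and $|\sigma-\sigma_n|\le b$, the Hausdorff distance between $Z_{P_n}(\sigma)$ and $\{\zeta_{i,n}\}$ is bounded by a constant depending only on the $\Phi_i$.*

When $\Phi_i$ has the form $\pm Q_\zeta$, we always normalize it to be $\pm Q$.

*Proof.* Extract successively the nonzero weak limits of translates of $v_{P_n}(\sigma_n)$. By quietness and (2.2), each is a soliton. Their squared norms add and are bounded below, so the process stops. The remainder has no local $L^2$ concentration, so it tends to $0$ in $L^{p+1}$, as in (2.4).

By quietness, the difference $g_n$ in (i) tends to $0$ in $L^{p+1}$ uniformly on bounded intervals about $\sigma_n$. Thus $\mathcal Dg_n\to0$ in $\mathcal Y$ and $\partial_\sigma g_n\to0$ in $L^2$ on such intervals. Multiplying by $\chi(\sigma)^2g_n$ gives the $H^1$ convergence. The averages of $\mathcal E_{P_n}$ then converge, and monotonicity finishes (i).

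By (i), $Z_{P_n}(\sigma)$ lies near the centres. Conversely, Lemma 2.2 gives a point near each centre where $m_{P_n}\ge2\eta_0$. By quietness that point belongs to $Z_{P_n}(\sigma)$. ∎

For $k\ge1$ define the injective linear maps
$$M_nV=e^{\sigma_n}(\Lambda_{1,n}^{-1}V,\dots,\Lambda_{k,n}^{-1}V)\in(\mathbb R^{1+N})^k.$$
After extraction their ranges converge to a subspace $F$. Put $F_0=F\cap\prod_i\operatorname{Sp}\Phi_i$.

**Lemma 3.3.** (i) *If $(P_n',\sigma_n)$ is also quiet and $M_n(P_n'-P_n)$ converges, then the limit lies in $F_0$.*

(ii) *Each of the $k$ coordinate projections is injective on $F_0$. If some $\Phi_i\ne\pm Q$, then $\dim F_0\le N-2$. If $k\ge2$, then $\dim F_0\le N-1$.*

*Proof.* (i) Let $(V_i)$ be the limit. The rescaled solutions
$$U_{i,n}(Y)=e^{-a\sigma_n}u(P_n+e^{-\sigma_n}\Lambda_{i,n}Y)\tag{3.1}$$
converge in $H^1_{\rm loc}(\mathcal C)$ to $U=U_{\Phi_i}$, and $(Y\cdot\nabla+a)U=0$. Quietness at $P_n'$ gives $((Y-V_i)\cdot\nabla+a)U=0$ on $\mathcal C\cap(V_i+\mathcal C)$. So $V_i\cdot\nabla U=0$ there. Every ray of $\mathcal C$ meets this set, and homogeneity gives $V_i\in\operatorname{Sp}\Phi_i$.

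(ii) On $F$, the number $\langle V_i,V_i\rangle$ does not depend on $i$. Since spines are spacelike, the projections are injective on $F_0$. The first bound now follows from Lemma 3.1(ii).

Suppose that $k\ge2$ and $\dim F_0=N$. Then $F_0$ projects onto $o^\perp$ in the first factor. So the maps $\Lambda_{2,n}^{-1}\Lambda_{1,n}$ are bounded on $N$ sequences of vectors converging to a basis of $o^\perp$. These vectors have bounded Minkowski products with $\xi_n=\Lambda_{1,n}^{-1}\zeta_{2,n}$. But $|\xi_n|\to\infty$, so a limit of $\xi_n/|\xi_n|$ is a nonzero null vector orthogonal to $o^\perp$. This is impossible. ∎

## 4. Non-degeneracy and regular points

**Proposition 4.1.** *Every $P\in\Gamma$ has $\Theta(P)\ge E_0$, and $Z_P(\sigma)\neq\emptyset$ for $\sigma\ge b_0$. Moreover, part (c) of the Theorem holds.*

*Proof.* For fixed $P$, any sequence $\sigma_n\to\infty$ is quiet. Hence either $\Theta(P)=0$ or $\Theta(P)\ge E_0$. In the second case, $Z_P(\sigma)\ne\emptyset$ for all $\sigma\ge b_0$, by Lemmas 3.2 and 2.3.

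*Step 1. If $\Theta(P)>0$, then no point $P+V\in\overline D$ has $V\ne0$ future null.* Otherwise, every $\zeta\in Z_P(\sigma)$ satisfies $\langle V,\zeta\rangle\ge c|V|e^{-C_0\sqrt\sigma}$. For large $\sigma$ this contradicts Lemma 2.4(i).

*Step 2. Non-characteristic points have $\Theta>0$* (compare [MZ16]). Suppose that $\Theta(P)=0$. For $Y'$ in the open cone $\{t<-\delta_*|x|\}$, the vertex $P_\lambda=P+\lambda Y'$ lies in $D$ for small $\lambda>0$. By monotonicity and continuity of the averaged energy, $(P_\lambda,-\log\lambda)$ is quiet with $k=0$ as $\lambda\to0$.

Thus $\lambda^au(P+\lambda\,\cdot)\to0$ in $H^1_{\rm loc}(\{t<-\delta_*|x|\})$. For a suitable $t_1\in[-2,-1]$ and small $\lambda$, its Cauchy data are small on the ball of radius $\frac12(1+\delta_*^{-1})|t_1|>|t_1|$. The local theory then extends $u$ past $P$, a contradiction.

*Step 3.* Given $P\in\Gamma$, let $P_0=(T(x_0),x_0)$ be an earliest point of $\Gamma$ in the closed past cone of $P$. Then $T(x)>T(x_0)-|x-x_0|$ for all $x\ne x_0$.

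We touch $\Gamma$ from below by a cone, as in [MZ08]. For each $\varrho>0$ and for $\delta_*<1$ close to $1$, the minimum of $T(x)+\delta_*|x-x_0|$ on $\overline B(x_0,\varrho)$ is attained in the interior. A minimum point is non-characteristic. By Step 2 and upper semicontinuity, $\Theta(P_0)\ge E_0$. Step 1 forces $P=P_0$, and then also gives (c). ∎

Call $P\in\Gamma$ *regular* if $v_P(\sigma)\to\pm Q_\zeta$ in $L^2$ for some $\zeta$.

**Proposition 4.2.** (i) *Let $(P_n,\sigma_n)$ be quiet, with $P_n\in\Gamma$, $k=1$ and $\Phi_1=\pm Q$. Then $P_n$ is regular for large $n$, and $\int_{\sigma_n}^\infty\|\partial_\sigma v_{P_n}\|_2\to0$.*

(ii) *The regular points form an open subset of $\Gamma$, lying over $\mathcal R_0$.*

*Proof.* (i) Write $v=v_{P_n}$ and $\mathcal I(\sigma)=\int_\sigma^\infty\|\partial_\sigma v\|_2^2$. Let $\varrho(\sigma)$ be the $L^2$ distance from $v(\sigma)$ to the family $\{\pm Q_\zeta\}$. By Proposition 4.1, $\alpha\mathcal I\le\mathcal E_{P_n}-E_0$. So $\mathcal I(\sigma_n-1)\to0$.

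We claim that, whenever $\varrho(\sigma)$ and $\mathcal I(\sigma-1)$ are small enough,
$$\varrho(\sigma)^2+\mathcal I(\sigma+1)\le C\omega^2,\qquad \omega^2:=\mathcal I(\sigma-1)-\mathcal I(\sigma+1)+e^{-c\sigma}.\tag{4.1}$$

Let $Q_\zeta$ be a closest point to $v(\sigma)$, changing the sign of $u$ if needed. Put $h=v-Q_\zeta$ and $A=-\Delta+\mu-pQ_\zeta^{p-1}$. Then $h(\sigma)\perp\ker A$. So on $[\sigma-1,\sigma+1]$ the kernel component of $h$ is $O(\omega)$. On this interval $\|h\|_{p+1}$ is small, and
$$\partial_\sigma^2h+2\alpha\partial_\sigma h+Ah=n(h)+G,\qquad \|n(h)\|_{(p+1)/p}=o(\|h\|_{p+1}).$$
Multiply by $\chi^2\operatorname{sgn}(A)h$, with $\chi$ a cutoff supported in the interval, and integrate by parts in $\sigma$. Lemma 3.1(iii) gives $\int\chi^2\|h\|_*^2\le C\omega^2$. Since $J(Q_\zeta+h)-E_0\le C\|h\|_*^2$, monotonicity gives $\mathcal E_{P_n}(\sigma+1)-E_0\le C\omega^2$. This proves (4.1).

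By continuity, (4.1) keeps $\varrho$ small for all $\sigma\ge\sigma_n$. Iterating it gives $\mathcal I(\sigma)\le o(1)e^{-c(\sigma-\sigma_n)}$ and $\varrho(\sigma)\to0$. This proves (i).

(ii) Let $v_P\to Q_\zeta$, and let $P_n\to P$ in $\Gamma$. Part (i) applies if $\sigma_n\to\infty$ slowly enough. This proves openness. It also shows that, for *every* $\sigma_n\to\infty$, the sequence $(P_n,\sigma_n)$ is quiet and $v_{P_n}(\sigma_n)\to Q_\zeta$.

Apply Lemma 3.3(i) to distinct $P_n,P_n'\to P$ in $\Gamma$, with $e^{-\sigma_n}=|P_n'-P_n|$. All limiting chord directions lie in $\zeta^\perp$. Hence $\Gamma$ has the spacelike tangent plane $\zeta^\perp$ at $P$, and $P$ is non-characteristic.

Now apply Lemma 3.2 at vertices $P_\lambda\in\Gamma$ with $(P_\lambda-P)/\lambda\to Y'\in\zeta^\perp$. The cones $Y'+\mathcal C$ cover the half-space $\{\langle Y,\zeta\rangle<0\}$. Therefore
$$\lambda^au(P+\lambda Y)\to\kappa_0\langle-Y,\zeta\rangle^{-a}$$
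in $H^1_{\rm loc}$ of this half-space. In particular, $(w,\partial_sw)$ converges to an ODE profile in $H^1\times L^2(|y|<1)$ along a sequence of times.

The trapping theorem [MZ16, Theorem 1] states that, at a non-characteristic point, sufficient closeness to an ODE profile in the energy norm at one time implies convergence to such a profile. So $P$ lies over $\mathcal R_0$. ∎

Let $\Sigma$ be the compact set of non-regular points of $\Gamma\cap\{|x|\le R\}$. Its projection contains $\Sigma_0\cap\{|x|\le R\}$, so it suffices to study $\Sigma$. By Lemma 3.3 and Propositions 4.1 and 4.2,
$$\text{every quiet sequence in }\Sigma\text{ has }k\ge1\text{ and }\dim F_0\le N-1.\tag{4.2}$$

## 5. Covering the singular set

Fix an integer $k_0>1+\sup\mathcal E_P/E_0$. For $\psi\in L^2(\mathbb H)$ define
$$\mathfrak e(\psi)=\inf\ \max\Big\{\Big\|\psi-\sum_{i=1}^k\pm Q_{\zeta_i}\Big\|_2,\ \max_{i\ne j}e^{-d(\zeta_i,\zeta_j)}\Big\}.$$
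The infimum is over $1\le k\le k_0$, the signs and the centres. The function $\mathfrak e$ is 1-Lipschitz. Write $\mathfrak e_P(\sigma)=\mathfrak e(v_P(\sigma))$.

For $P\in\Gamma$ and $\sigma\ge b_0$ define the norm
$$|V|_{P,\sigma}=e^\sigma\sup_{\zeta\in Z_P(\sigma)}|V|_\zeta.$$
By Lemma 2.3, for $b\ge0$,
$$e^{\sigma-C_0\sqrt\sigma}|V|\le|V|_{P,\sigma}\le e^{\sigma+C_0\sqrt\sigma}|V|,\qquad |V|_{P,\sigma+b}\le Ce^{b+C\sqrt b}|V|_{P,\sigma}.\tag{5.1}$$
A set $A\subset\Sigma$ is a *$\sigma$-cell* if $|P'-P|_{P,\sigma}\le1$ for all $P,P'\in A$.

**Lemma 5.1.** *Given $\varepsilon,\eta>0$, there is $\delta>0$ with the following property. Let $A$ be a $\sigma$-cell such that $\sigma$ is $\delta$-quiet for all its points. Put $m=N-2$ if $\mathfrak e_P(\sigma')>\eta$ for some $P\in A$ and $\sigma'\in[\sigma,\sigma+1/\delta]$. Otherwise put $m=N-1$. Then, for some integer $b\in[1,1/\delta]$, $A$ splits into at most $\frac12e^{(m+\varepsilon)b}$ $(\sigma+b)$-cells.*

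*Proof.* Take counterexamples $A_n,\sigma_n$ with $\delta_n\to0$ and a fixed $m$. Choose $P_n\in A_n$, using the point in the hypothesis if $m=N-2$, and apply Lemma 3.2. If $m=N-2$, then $\liminf\mathfrak e_{P_n}(\sigma_n)\ge\eta$, so some $\Phi_i\ne\pm Q$. In both cases $\dim F_0\le m$.

The sets $M_n(A_n-P_n)$ are bounded by Lemma 3.2(ii). By Lemma 3.3(i) they lie within $o(1)$ of $F_0$.

By Lemma 2.4(ii), for all $P'\in A_n$ the set $Z_{P'}(\sigma_n)$ lies within a bounded distance of the centres $\zeta_{i,n}$. Hence
$$|V|_{P',\sigma_n+b}\le Ce^{b+C\sqrt b}|M_nV|.$$
For fixed $b$ and large $n$, cover a bounded part of $F_0$ by balls of radius $ce^{-b-C\sqrt b}$. This splits $A_n$ into $Ce^{m(b+C\sqrt b)}$ $(\sigma_n+b)$-cells, with $C$ independent of $b$. For large $b$ this is a contradiction. ∎

**Proposition 5.2.** *Let $\varepsilon,\eta>0$, $0\le\sigma_1\le\sigma_2$, $\sigma_2\ge1$ and $h\ge0$. Consider the points $P\in\Sigma$ in a ball of radius $e^{-\sigma_1}$ for which $\{\sigma\in[\sigma_1,\sigma_2]:\mathfrak e_P(\sigma)>\eta\}$ has measure at least $h$. They are covered by*
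$$\exp\big((N-1+\varepsilon)(\sigma_2-\sigma_1)-h+C_{\varepsilon,\eta}\sqrt{\sigma_2}\big)$$
*balls of radius $e^{-\sigma_2}$.*

*Proof.* By (5.1), the set splits into $e^{C\sqrt{\sigma_2}}$ cells at the first integer time after $\max(\sigma_1,b_0)$. Give each weight $1$. Subdivide a $\sigma$-cell with $\sigma<\sigma_2$ as follows.

* Split its $\delta$-quiet points by Lemma 5.1, multiplying the weight of each piece by $e^{-(m+\varepsilon)b}$.
* Split its other points into $\frac12e^{C\sqrt{\sigma_2}}$ $(\sigma+1)$-cells using (5.1), multiplying the weight of each piece by $e^{-C\sqrt{\sigma_2}}$.

The total weight does not increase. Along the chain of cells containing a point $P$, the second operation occurs at most $2M(\delta)$ times. Every step of the first kind that contains a time with $\mathfrak e_P>\eta$ has $m=N-2$. So each final cell has weight at least
$$\exp\big(-(N-1+\varepsilon)(\sigma_2-\sigma_1)+h-C_{\varepsilon,\eta}\sqrt{\sigma_2}\big).$$
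This bounds their number. By (5.1), each is covered by $e^{C\sqrt{\sigma_2}}$ balls of radius $e^{-\sigma_2}$. ∎

**Proof of (b).** Let $P\in\Sigma$ be non-characteristic, let $\sigma$ be large, and let $m_P(\sigma,\zeta)\ge\eta_0$ with $\zeta=(\zeta_0,\zeta')\neq o$. Lemma 2.4(i) with $V=-e^{-\sigma}(\delta_*,\zeta'/|\zeta'|)$ gives $|\zeta'|-\delta_*\zeta_0\le C$. Thus $Z_P(\sigma)$ stays bounded.

Consequently, every sequence $v_P(\sigma_n)$ with $\sigma_n\to\infty$ has a subsequence converging in $L^2$ to a single soliton. By Proposition 4.2 this soliton is not of the form $\pm Q_\zeta$. So $\liminf_{\sigma\to\infty}\mathfrak e_P(\sigma)>0$.

By Proposition 5.2, each set $\{P\in\Sigma:\mathfrak e_P>1/n\text{ on }[n,\infty)\}$ has upper box dimension at most $N-2$. Taking the union over $n$ proves (b). ∎

## 6. Exponential flatness

### 6.1 Measuring translation invariance

For $\sigma\ge1$ let
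$$\Omega_\sigma=(\sigma-2,\sigma+2)\times B\big(o,(2C_0+2)\sqrt\sigma\big),\qquad [\varphi]_\sigma=\|\varphi\|_{H^{-1}(\Omega_\sigma)}.$$
Let $\partial_Wv_P=\tau^a(W\cdot\nabla u)(P-\tau z)$ be the derivative with respect to the vertex. Define the seminorm
$$\mathcal N_{P,\sigma}(W)=e^{-\sigma}[\partial_Wv_P]_\sigma,\qquad W\in\mathbb R^{1+N}.$$

For $P+V_j\in\mathcal P$ with $|V_j|\le\varrho e^{-\sigma}$, and $\varphi=v_{P+V_1}-v_{P+V_2}$, we have
$$[\varphi]_\sigma\le e^{C\sqrt\sigma}\varrho,\qquad [\varphi-\partial_{V_1-V_2}v_P]_\sigma\le e^{C\sqrt\sigma}\varrho^2,\tag{6.1}$$
$$\mathcal N_{P,\sigma}(W)\le e^{C\sqrt\sigma}|W|,\qquad |\mathcal N_{P+V_1,\sigma}(W)-\mathcal N_{P,\sigma}(W)|\le e^{C\sqrt\sigma}\varrho|W|.\tag{6.2}$$
Indeed, rescale spacetime by $e^\sigma$. On a unit neighbourhood of $\Omega_\sigma$, the first two derivatives of the coordinate change and its inverse, and the $H^1$ norm of the rescaled solution, are at most $e^{C\sqrt\sigma}$. For $\varrho\le e^{-C\sqrt\sigma}$, the estimates are Taylor's formula for translations of an $H^1$ function. For larger $\varrho$ they follow from Lemma 2.1.

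Call a subspace $L$ *$\eta$-invariant at $(P,\sigma)$* if $\mathcal N_{P,\sigma}(W)\le\eta|W|$ for all $W\in L$.

**Lemma 6.1.** *There are $C_2,C_3$ such that for each $\rho\ge1$ there is $\delta(\rho)>0$ with the following property. Let $P\in\Sigma$, let $\sigma$ be $\delta(\rho)$-quiet for $P$, and let $L$ be $e^{-C_2\sqrt\sigma}$-invariant at $(P,\sigma)$, with $\dim L\ge N-1$.*

*Then $L$ is spacelike and $\dim L=N-1$. There are points $\zeta_1,\dots,\zeta_k$, $2\le k\le k_0$, on the geodesic $\mathbb H\cap L^\perp$, at mutual distances at least $\rho$, such that*
$$\Big\|v_P(\sigma)-\sum\pm Q_{\zeta_i}\Big\|_2+|\mathcal E_P(\sigma)-kE_0|\le1/\rho.$$
*Moreover, $Z_P(\sigma)$ is within Hausdorff distance $C_3$ of $\{\zeta_i\}$.*

*Proof.* Take $C_2=C_0+1$. It suffices to verify the conclusion along a subsequence of any quiet sequence with such subspaces $L_n$.

If $W_n\in L_n$ and $|M_nW_n|=1$, then $|W_n|\le Ce^{-\sigma_n+C_0\sqrt{\sigma_n}}$. Hence $[\partial_{W_n}v_{P_n}]_{\sigma_n}\to0$. In the notation (3.1), the derivative of $U_{i,n}$ along the $i$-th component of $M_nW_n$ thus tends to $0$ in distributions on $\{e^{-2}<\tau<e^2\}$. By homogeneity, the subspaces $M_nL_n$ converge, after extraction, to a subspace of $F_0$.

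By (4.2), Lemma 3.3(ii) and Proposition 4.2, we get $\dim L_n=N-1$, all $\Phi_i=\pm Q$, and $k\ge2$. By injectivity of the projections, $\Lambda_{i,n}^{-1}L_n$ converges to an $(N-1)$-dimensional subspace of $o^\perp$. So $L_n$ is spacelike and $d(\zeta_{i,n},\mathbb H\cap L_n^\perp)\to0$. Project the centres onto this geodesic and use Lemma 3.2. ∎

Here is a consequence. Suppose that $\sigma$ is $\delta(1)$-quiet for $P\in\Sigma$, and that $L$ has dimension $N-1$ and is $\eta$-invariant at $(P,\sigma)$. Then
$$|W|\le1,\quad\mathcal N_{P,\sigma}(W)\le\eta\quad\Longrightarrow\quad\operatorname{dist}(W,L)\le3\eta e^{C_2\sqrt\sigma}.\tag{6.3}$$
Indeed, $L+\mathbb RW$ is $3\eta/\operatorname{dist}(W,L)$-invariant, and no $N$-dimensional space is $e^{-C_2\sqrt\sigma}$-invariant.

### 6.2 Differences of solutions

For two vertices let $\varphi=v_{P'}-v_P$. It solves $\mathcal D\varphi=q\varphi+F$, where $q=\int_0^1f'(v_P+t\varphi)\,dt$ and $F$ satisfies the bound in (2.2).

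**Lemma 6.2.** *For $\sigma\ge1$,*
$$\|\varphi\|_\sigma\le Ce^{-c\sigma}+C\sup_{1\le j\le\sigma}e^{-c(\sigma-j)}[\varphi]_j.$$
*In particular, $\|\varphi\|_\sigma\le Ce^{-c\sigma}+e^{\sigma+C\sqrt\sigma}|P'-P|$.*

*Proof.* Outside $B(o,C_0\sqrt\sigma)$, the potential $q$ has $L^r$ norm at most $\varepsilon_1/2$, by the choice of $\eta_0$. It is also bounded in $L^{r_1}$ for some $r_1>r$. So $q=q_1+q_2$, where $\|q_1\|_r\le\varepsilon_1$, and $q_2$ is bounded and supported in this ball.

Put $x_j=\sup_{j\le\sigma\le j+1}\|\varphi\|_\sigma$ for integers $j$. By (L3),
$$x_n\le Ce^{-cn}+C\max_{1\le j\le n}e^{-c(n-j)}\|\varphi\|_{L^2([j,j+1]\times B(o,C_0\sqrt{j+1}))}.$$
The norms $\|\varphi\|_\sigma$ control the spacetime $H^{1/2}$ norm on unit intervals. After a cutoff, interpolation bounds the last $L^2$ norm by
$$\varepsilon(x_{j-1}+x_j+x_{j+1})+C_\varepsilon[\varphi]_j.$$
By (L1), $x_{j+1}\le C(x_j+e^{-cj})$. Multiply by $e^{cn}$, take the maximum over the indices up to $n$, and absorb the terms containing $\varepsilon$. The second statement follows from (6.1). ∎

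The next lemma is a three-interval inequality of the kind used by Simon [Si].

**Lemma 6.3.** *There are $b_1\ge2$ and $\varepsilon_0>0$ with the following property. Suppose that $\mathfrak e(\psi)\le\varepsilon_0$, and that $v_P$ and $v_{P'}$ stay within $\varepsilon_0$ of $\psi$ in $L^2$ on $[\sigma-b_1,\sigma+b_1]$. Then*
$$\|\varphi\|_{\sigma+b_1}\le e^{1.01b_1}\|\varphi\|_\sigma+Ce^{-c\sigma},\tag{6.4}$$
$$\|\varphi\|_\sigma\le\tfrac14\big(e^{b_1/2}\|\varphi\|_{\sigma-b_1}+e^{-b_1/2}\|\varphi\|_{\sigma+b_1}\big)+Ce^{-c\sigma}.\tag{6.5}$$

*Proof.* Take centres realizing $\mathfrak e(\psi)$ up to $\varepsilon_0$. Put $q_0=p\sum Q_{\zeta_i}^{p-1}$ and $A=-\Delta+\mu-q_0$. As $\varepsilon_0\to0$, we have $\|q-q_0\|_r\to0$ uniformly, by interpolation with the $H^1$ bound.

The negative spectrum of $A$ approaches $\{-(1+2\alpha),0\}$ as $\varepsilon_0\to0$. Indeed, a normalized eigenfunction $h$ with eigenvalue at most $-c$ satisfies $\int q_0h^2\ge c$. It therefore has a nonzero weak limit near one of the centres, and Lemma 3.1(iii) applies to that limit.

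The exponents of the frozen equation $\mathcal D\varphi=q_0\varphi$ are $-\alpha\pm\sqrt{\alpha^2-A}$. The $H^{\pm1/2}$ norms are uniformly equivalent to those defined by $(A+C)^{\pm1/4}$. So for small $\varepsilon_0$, the spectral theorem splits the phase space into two invariant subspaces with uniformly bounded projections. Over a time $b\ge0$:

* on the first, norms grow by a factor between $ce^{0.9b}$ and $Ce^{1.001b}$;
* on the second, they grow by at most $Ce^{0.1b}$.

For $b_1$ large, frozen solutions therefore satisfy (6.4) and (6.5) with half the stated coefficients and no error term. Fix this $b_1$, decrease $\varepsilon_0$, and apply (L1) and (L2). ∎

Fix $\delta_0\le\min(\delta(4/\varepsilon_0),\delta(1),\varepsilon_0/4,1/b_1)$. Take it so small that, if $\sigma$ is $\delta_0$-quiet for $P$ and $P'$, then $\|\varphi\|_{\sigma'}$ varies by less than $\varepsilon_0/4$ on $|\sigma'-\sigma|\le b_1$. This is possible by interpolation with Lemma 2.1. Indeed, $v$ varies little in $L^2$, while $\partial_\sigma v$ is small in $H^{-1}$, because it has small integral and is uniformly Hölder continuous in $H^{-1}$ by (2.2).

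Call $\sigma$ *standard* for $P$ if it is $\delta_0$-quiet and $\mathfrak e_P(\sigma)\le\varepsilon_0$. Put
$$\lambda_1=\frac1{80C_1},\qquad \beta=\frac1{100N}.$$
An interval $I=[s-\ell,s+\ell]$ is *admissible* if $K\sqrt s\le\ell\le\lambda_0s$. Here $\lambda_0$ is a small constant and $K$ is a large one; in particular $s$ is large. Let $A(I)$ be the set of $P\in\Sigma$ for which every time in $I$ is standard.

**Lemma 6.4.** *Let $I$ be admissible, let $I'=[s-\ell/4,s-\ell/8]$, and let $P\in A(I)$.*

(i) *If $P'=P+V\in A(I)$ and $|V|\le e^{-s}$, then $\mathcal N_{P,\sigma}(e^sV)\le e^{-\ell/9}$ for $\sigma\in I'$.*

(ii) *If $|W|=1$ and $\mathcal N_{P,\sigma}(W)\le e^{-\ell/10}$ for $\sigma\in I'$, then $\mathcal N_{P,\sigma}(W)\le e^{-\ell/20}$ for $\sigma\in[s,s+\ell+\lambda_1\ell]$.*

*Proof.* Choose $\lambda_0$ so that the errors $Ce^{-c\sigma}$ are at most $e^{-10\ell}$ for $\sigma\ge s-\ell$. Factors $e^{C\sqrt s}$ are absorbed by taking $K$ large.

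(i) Let $\sigma_j=s-\ell+jb_1$ for $0\le j\le n$, with $\sigma_n\in[s+\ell/2,s+\ell/2+b_1]$. Put $y_j=e^{(\sigma_n-\sigma_j)/2}\|\varphi\|_{\sigma_j}$. Lemma 6.2 gives $y_0\le e^{-\ell/5}$.

Suppose that $\|\varphi\|_{\sigma_j}\le\varepsilon_0/2$ for all $j<m$, where $m\le n$. Then (6.5), with $\psi=v_P(\sigma_j)$, gives
$$y_j\le\tfrac14(y_{j-1}+y_{j+1})+e^{-\ell/5}\qquad(0<j<m).$$
Looking at the largest $y_j$, we obtain
$$y_j\le\max(y_m,2e^{-\ell/5})\qquad(0\le j\le m).\tag{6.6}$$
If $\|\varphi\|_{\sigma_m}>\varepsilon_0/2$, this gives $y_{m-1}\le y_m$, and so $\|\varphi\|_{\sigma_{m-1}}\le e^{-1}\|\varphi\|_{\sigma_m}$. That contradicts the choice of $\delta_0$.

Thus (6.6) holds with $m=n$, and $y_n\le\varepsilon_0/2$. Using (L1) between the grid times, we get
$$\|\varphi\|_\sigma\le Ce^{(\sigma-s)/2-\ell/4}\qquad(s-\ell\le\sigma\le s).$$
By (6.1), for $\sigma\in I'$,
$$\mathcal N_{P,\sigma}(e^sV)\le Ce^{(s-\sigma)/2-\ell/4}+e^{C\sqrt s-(s-\sigma)}\le e^{-\ell/9}.$$

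(ii) Put $h=e^{-s-2\ell}$, $P_2=P-2ho$ and $P_1=P_2+hW$. Both points lie in the past of $P$, hence in $\mathcal P$. Let $\varphi=v_{P_1}-v_{P_2}$.

For $s-\ell\le\sigma\le s+3\ell/2$, Lemma 6.2 shows that both $v_{P_j}$ are within $\varepsilon_0/2$ of $v_P$. For the same times, (6.1) gives
$$\big|[\varphi]_\sigma-he^\sigma\mathcal N_{P,\sigma}(W)\big|\le he^\sigma e^{-\ell/3}.\tag{6.7}$$
For $\sigma\le s-\ell/4$, (6.1) also gives $[\varphi]_\sigma\le he^{s-\ell/4+C\sqrt s}$. Thus Lemma 6.2 at $\sigma_*=s-\ell/8$ yields
$$\|\varphi\|_{\sigma_*}\le Che^{\sigma_*}e^{-\ell/10}.$$
Iterate (6.4) up to time $s+\ell$, and use (L1) afterwards. For $\sigma_*\le\sigma\le s+\ell+\lambda_1\ell+2$ we get
$$\|\varphi\|_\sigma\le Che^\sigma e^{-\ell/10+\ell/80+\ell/80}.$$
Now (6.7) concludes the proof. ∎

**Lemma 6.5.** *For admissible $I$ there is a subset $A'(I)\subset A(I)$ with the following properties.*

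(i) *The part of $A'(I)$ in any ball of radius $e^{-(s-\ell)}$ is covered by $e^{2(N-1)\ell-\beta\ell/2}$ balls of radius $e^{-(s+\ell)}$.*

(ii) *Each $P\in A(I)\setminus A'(I)$ has an $(N-1)$-dimensional subspace that is $e^{-\ell/20}$-invariant at $(P,\sigma)$ for all $\sigma\in[s,s+\ell+\lambda_1\ell]$.*

*Proof.* Let $A'(I)$ consist of those $P\in A(I)$ for which $A(I)\cap B(P,e^{-s})$ lies within $e^{-s-\beta\ell}$ of an affine $(N-2)$-plane.

For (i), use Proposition 5.2 with $h=0$ and $\varepsilon=\beta/8$ on $[s-\ell,s]$ and on $[s+\beta\ell,s+\ell]$. Between these scales, the definition of $A'(I)$ gives a factor $Ce^{(N-2)\beta\ell}$. The product satisfies the stated bound if $K$ is large.

If $P\notin A'(I)$, choose successively $P+V_1,\dots,P+V_{N-1}\in A(I)$ with $|V_j|\le e^{-s}$, such that each $e^sV_j$ is at distance at least $e^{-\beta\ell}$ from the span of its predecessors. A unit vector in the span of the $e^sV_j$ has coefficients at most $Ce^{(N-1)\beta\ell}$. By Lemma 6.4(i), it satisfies the hypothesis of Lemma 6.4(ii). ∎

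### 6.3 Most singular points are flat

Given $\theta>0$, call $P\in\Sigma$ *flat at the integer $s$* if some $(N-1)$-dimensional subspace is $e^{-\theta s}$-invariant at $(P,\sigma)$ for all $\sigma\in[(1-\theta)s,s]$.

**Proposition 6.6.** *There is $\theta\in(0,1/2)$ such that, for large $s$, the points of $\Sigma$ that are not flat at $s$ are covered by $e^{(N-1-\theta)s}$ balls of radius $e^{-s}$.*

*Proof.* Let $\lambda=\min(\lambda_0/2,\lambda_1/8)$ and $M=M(\delta_0)$. For large $s$ and each $P$, one of the intervals $[s-\lambda^js,s-\lambda^{j+1}s]$, $1\le j\le2M+1$, consists of $\delta_0$-quiet times. Fix $j$, call this interval $I_*$, and put $l=\lambda^js$. It suffices to treat the points that are quiet on $I_*$. Let $\beta'>0$ be a small constant, chosen after $K$.

The points for which $\{\sigma\in I_*:\mathfrak e_P>\varepsilon_0/2\}$ has measure at least $\beta'l$ satisfy a bound of the required form. This follows from Proposition 5.2 on $[0,s]$, with $\varepsilon=\beta'\lambda^j/2$.

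For any other point $P$, consider the components of $\{\sigma\in I_*:\mathfrak e_P<\varepsilon_0\}$ that meet $\{\mathfrak e_P\le\varepsilon_0/2\}$. In each, except possibly the last, $\mathfrak e_P$ rises from $\varepsilon_0/2$ to $\varepsilon_0$. Their number is therefore at most
$$1+\frac2{\varepsilon_0}\int_{I_*\cap\{\mathfrak e_P>\varepsilon_0/2\}}\|\partial_\sigma v_P\|_2\le1+C\sqrt{\beta'l}.$$
Discard those shorter than $3K\sqrt s$, and round the endpoints of the others inwards to integers. If $\beta'$ is small, this leaves disjoint admissible intervals $I_1<\dots<I_m$ of total length at least $3l/4$, with $P\in A(I_i)$ for each $i$.

Suppose that $P\notin A'(I_i)$. For $K$ large, Lemmas 6.5(ii) and 6.1 give $\mathfrak e_P\le\varepsilon_0/2$ at the right endpoint of the corresponding component. That endpoint must then be the right endpoint of $I_*$, so $i=m$. If also $|I_m|\ge l/2$, Lemma 6.5(ii) gives a subspace that is $e^{-l/80}$-invariant on $[s-l/4,s]$. In that case $P$ is flat at $s$, provided $\theta\le\lambda^{2M+1}/80$.

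So each remaining non-flat point lies in $A'(I_i)$ for every member of a family of disjoint admissible intervals of total length at least $l/4$. A family has at most $l/(2K\sqrt s)$ members, and there are at most $e^{C\sqrt s\log s}$ families. For a fixed family, refine a covering through the scales as follows.

* On $[0,s-l]$, use Proposition 5.2 with $h=0$ and $\varepsilon=\beta\lambda^j/100$.
* On the intervals of the family, use Lemma 6.5(i).
* On the gaps in $[s-l,s]$, use Proposition 5.2 with $h=0$ and $\varepsilon=\beta/64$.

The logarithm of the number of balls is at most
$$(N-1)s-\frac{\beta l}{16}+\frac{\beta l}{100}+\frac{\beta l}{64}+\frac{Cl}K+O(\sqrt s),$$
with $C$ independent of $K$ and $j$. For large $K$ this is at most $(N-1)s-\beta l/50+O(\sqrt s)$. Sum over the families and over $j$, and decrease $\theta$. ∎

## 7. The measure of the flat part

Let $G_n$ be the set of points of $\Sigma$ that are flat at every integer $s\ge n$. It is compact by (6.2). Throughout this section $n$ is large, constants are independent of $n$, and
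$$r_n=e^{-(1+\theta/4)n}.$$

**Lemma 7.1.** *Each $P\in G_n$ has a spacelike $(N-1)$-dimensional subspace $L(P)$ that is $e^{-\theta\sigma/3}$-invariant at $(P,\sigma)$ for all $\sigma\ge(1-\theta)n$. The Minkowski-orthogonal projection $\pi_P$ onto $L(P)$ satisfies*
$$\|\pi_P\|\le e^{C\sqrt n},\qquad \|\pi_P-\pi_{P'}\|\le|P-P'|^{\theta/8}\quad\text{for }P,P'\in G_n,\ |P-P'|\le r_n.\tag{7.1}$$
*The set $G_n$ is countably $(N-1)$-rectifiable, with tangent plane $L(P)$ almost everywhere.*

*Proof.* Let $L_s$ be the subspace given by flatness at $s$. The time windows for $s$ and $s+1$ share a $\delta_0$-quiet time. By (6.3), the angle between $L_s$ and $L_{s+1}$ is at most $e^{-\theta s/2}$. So $L_s$ converges to a subspace $L(P)$, and (6.2) gives the stated invariance.

Apply Lemma 6.1 at a quiet time within a bounded distance of $n$. It shows that $L(P)$ is spacelike, and that the geodesic $\gamma_P=\mathbb H\cap L(P)^\perp$ passes within $C\sqrt n$ of $o$. A Lorentz map of norm at most $e^{C\sqrt n}$ therefore carries $L(P)$ into $o^\perp$. This bounds $\pi_P$.

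Write $|P-P'|=e^{-(1+\theta/4)s}$ with $s\ge n$, and take a quiet time $\sigma=s+O(1)$ for $P$. By (6.2), $L(P')$ is $e^{-\theta s/4+C\sqrt s}$-invariant at $(P,\sigma)$. Using (6.3) and the same Lorentz map,
$$\|\pi_P-\pi_{P'}\|\le e^{-\theta s/4+C\sqrt s}\le|P-P'|^{\theta/8}.$$

By Lemma 6.1, $G_n$ is the union over $m$ of the closed sets $G_{n,m}$ on which all times $\sigma\ge m$ are standard. Let $P,P+V\in G_{n,m}$, with $|V|=e^{-s}$ small. Lemma 6.4(i) with $\ell=\lambda_0s$, together with (6.3), shows that $\operatorname{dist}(V/|V|,L(P))\to0$ uniformly as $|V|\to0$. Since $L$ is continuous, $G_{n,m}$ is locally contained in a Lipschitz graph and is tangent to $L$. ∎

The next lemma plays the role of the one-dimensional isolatedness theorem of [MZ12b], in a uniform form.

**Lemma 7.2.** *Let $A\subset G_n$ have diameter at most $r_n$, and suppose that*
$$|\pi_{P'}(P'-P)|\le|P'-P|^{1+\theta/20}\qquad\text{for all }P,P'\in A.\tag{7.2}$$
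*Then $A$ has at most $C$ points.*

*Proof.* We may assume that $A$ is finite. Let $P,P'\in A$ and $V=P'-P$. By Lemma 2.4(i) there is $C_4$ such that
$$-e^\sigma\langle V,\zeta\rangle\le C_4\quad\text{if }\zeta\in Z_{P'}(\sigma)\text{ and }e^{2\sigma}|\langle V,V\rangle|\le1.\tag{7.3}$$
Put $B=2C_4+2$. By (5.1) there is $B'$ such that $|V|_{P',\sigma}\le B$ implies $|V|_{P',\sigma'}\le B'$ for $\sigma'\in[\sigma,\sigma+2]$.

*Step 1. There is $\nu\in(0,1)$ such that, for small $\delta$, the following holds. If $\sigma\ge n$ is $\delta$-quiet for $P$, $|V|_{P',\sigma}\le B'$ and $e^{2\sigma}|\langle V,V\rangle|\le\nu$, then $|V|_{P',\sigma}\le B$.*

Otherwise some $\zeta\in Z_{P'}(\sigma)$ has $e^\sigma|V|_\zeta>B$, and so $e^\sigma|\langle V,\zeta\rangle|\ge B/2$. By (7.3) the product is positive. Thus, in the frame of $\zeta$, the vector $e^\sigma V$ is within $O(\nu)$ of a future null vector with time component at least $1$.

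Lemma 2.4(ii) gives $\zeta'\in Z_P(\sigma-b_{B'})$ with $d(\zeta,\zeta')\le C_{B'}$. For small $\nu$ we get $e^\sigma\langle V,\zeta'\rangle\ge c$, with $c>0$ independent of $\nu$ and $\delta$. By quietness, $m_P(\sigma+b,\zeta')\ge\eta_0/2$ for $0\le b\le1/\delta$.

Lemma 2.4(i) now gives $ce^b\le C(\eta_0/2)$ whenever $b\le1/\delta$ and $\nu e^{2b}\le1$. This is false if $\nu$ and $\delta$ are small enough.

*Step 2. There is $b_2$ such that, for small $\delta$ and large $n$, the following holds. If $\sigma\ge n+b_2$ is $\delta$-quiet for $P$, and $|V|_{P',\sigma'}\le B'$ for $\sigma'\in[\sigma-b_2,\sigma]$, then $e^{2\sigma}|\langle V,V\rangle|\le\nu$.*

Take $\rho=4C_3+2C_{B'}+1$ and $b_2=M(\delta(\rho))+1$. Some $\sigma'\in[\sigma-b_2,\sigma]$ is $\delta(\rho)$-quiet for $P'$. Lemma 6.1 gives $\xi_1,\xi_2\in\gamma_{P'}$ with $d(\xi_1,\xi_2)\ge\rho$, each within $C_3$ of $Z_{P'}(\sigma')$. By Lemma 2.4(ii), each is within $C_3+C_{B'}$ of $Z_P(\sigma'-b_{B'})$.

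Apply Lemma 6.1 to $P$ at time $\sigma'-b_{B'}$, with a parameter $\rho'$. This parameter may be as large as we wish if $\delta$ is small. By the choice of $\rho$, the points $\xi_1,\xi_2$ are near *different* centres of $P$. Hence $d(\xi_1,\xi_2)\ge\rho'-\rho$.

By (5.1), $|V|\le e^{-\sigma+C\sqrt\sigma}$. So (7.2) gives $e^\sigma|\pi_{P'}V|_{\xi_j}=o(1)$ as $n\to\infty$. The vector $V^\perp=V-\pi_{P'}V$ lies in the Lorentzian plane containing $\gamma_{P'}$. Null coordinates in that plane give
$$|\langle V^\perp,V^\perp\rangle|\le2e^{-d(\xi_1,\xi_2)}|V^\perp|_{\xi_1}|V^\perp|_{\xi_2}.$$
Since $e^\sigma|V|_{\xi_j}\le C$, with $C$ independent of $\rho'$, we obtain
$$e^{2\sigma}|\langle V,V\rangle|\le Ce^{-\rho'}+o(1)\le\nu.$$

*Step 3. Counting.* Fix $\delta$ as in Steps 1 and 2. By (5.1), choose $\varepsilon_2>0$ such that $|V|_{P',\sigma_1}\le\varepsilon_2$ implies $|V|_{P',\sigma}\le1$ on $[\sigma_1,\sigma_1+b_2]$. Call $A_1\subset A$ *small at the integer $\sigma_1\ge n$* if $|P'-P|_{P',\sigma_1}\le\varepsilon_2$ for all $P,P'\in A_1$. The set $A$ is small at $n$.

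Let $A_1$ be small at $\sigma_1$ and have at least two points. For $P\in A_1$, let $\sigma(P)$ be the first integer $\ge\sigma_1$ that is not $\delta$-quiet for $P$, or $\infty$ if there is none. Choose $P$ maximizing $\sigma(P)$. Steps 1 and 2 give, by induction,
$$|P'-P|_{P',\sigma}\le B\qquad\text{for all }P'\in A_1\text{ and all integers }\sigma_1\le\sigma<\sigma(P).$$
By (5.1), this forces $\sigma(P)<\infty$. Put $\sigma_2=\sigma(P)+1$. Then $|P'-P|_{P',\sigma_2}\le B'$ for all $P'\in A_1$.

Cover $Z_P(\sigma_2-b_{B'})$ by $C$ unit balls with centres $\zeta_j$. By Lemma 2.4(ii), each $Z_{P'}(\sigma_2)$ is within bounded Hausdorff distance of a subset of these centres. Group the points $P'$ according to that subset.

Within one group, all the norms $|\cdot|_{P',\sigma_2}$ are uniformly equivalent to a single norm, and the group lies in a ball of bounded radius about $P$ for that norm. Thus $A_1$ splits into at most $C$ sets that are small at $\sigma_2$.

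By the choice of $P$, every point of $A_1$ has a non-quiet integer in $[\sigma_1,\sigma_2)$. A point has at most $2M(\delta)$ such integers. So repeated splitting ends with singletons after at most $2M(\delta)$ rounds, and $\#A\le C^{2M(\delta)}$. ∎

**Lemma 7.3.** *If $G\subset G_n$ is a Borel set of diameter at most $r_n$, then $\mathcal H^{N-1}(G)\le e^{C\sqrt n}r_n^{N-1}$.*

*Proof.* By rectifiability, we may assume that $\mathcal H^{N-1}(G)<\infty$. We construct a map with differential $\pi_P$ on half of $G$, in the spirit of Alberti's Lusin theorem for gradients [Al].

Take nested dyadic grids of side $h_j=2^{-j}r_n$, $j\ge0$, translated at random. Let $G'$ be the set of $P\in G$ that, for every $j$, are at distance at least $ch_j/(j+1)^2$ from the boundary of their cube of level $j$. If $c$ is small, each point is retained with probability at least $1/2$. Fix a translation for which $\mathcal H^{N-1}(G')\ge\frac12\mathcal H^{N-1}(G)$.

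Choose a point of $G$ in each cube that meets $G$. For $P\in G'$, let $P_j$ be the point chosen in its cube of level $j$. Fix also $P_{-1}\in G$, and define
$$\Pi(P)=\pi_{P_{-1}}(P-P_{-1})+\sum_{j\ge0}(\pi_{P_j}-\pi_{P_{j-1}})(P-P_j).$$
By (7.1), the $j$-th term is $O(h_j^{1+\theta/8})$.

Let $P$ and $P'=P+V$ be distinct points of $G'$, first separated at level $j$. Then $ch_j/(j+1)^2\le|V|\le Ch_j$. In $\Pi(P')-\Pi(P)$, the terms before level $j$ telescope to $\pi_{P_{j-1}}V$. Therefore
$$\Pi(P')-\Pi(P)=\pi_{P'}V+O(h_j^{1+\theta/8})=\pi_{P'}V+O(|V|^{1+\theta/16}).\tag{7.4}$$

Let $\Pi_0$ be $\Pi$ followed by the Euclidean orthogonal projection onto $L(P_{-1})$. By (7.1), this projection shrinks vectors in each $L(P)$ by at most a factor $2$. So $\Pi_0$ is Lipschitz on $G'$, with tangential Jacobian at least $2^{1-N}$. Its image lies in a ball of radius $e^{C\sqrt n}r_n$.

By (7.4), the fibres of $\Pi_0$ satisfy (7.2), so each has at most $C$ points. The area formula concludes the proof. ∎

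**Proof of (a) and (d).** A point of $\Sigma\setminus\bigcup_nG_n$ is non-flat at infinitely many integers. By Proposition 6.6, this set has $\mathcal H^{N-1}$ measure zero. Rectifiability now follows from Lemma 7.1.

The points of $G_n\setminus G_{n-1}$ are not flat at $n-1$. By Proposition 6.6, they are covered by $Ce^{(N-1-\theta)n}e^{(N+1)\theta n/4}$ cubes in $\mathbb R^{1+N}$ of diameter $r_n$. Lemma 7.3 gives
$$\mathcal H^{N-1}(G_n\setminus G_{n-1})\le e^{C\sqrt n}\,e^{(N-1-\theta)n+(N+1)\theta n/4}\,r_n^{N-1}=e^{C\sqrt n-\theta n/2}.$$
This is summable. For a fixed large $n_0$, Lemma 7.3 also gives $\mathcal H^{N-1}(G_{n_0})<\infty$. Hence $\mathcal H^{N-1}(\Sigma)<\infty$, and projection to $\mathbb R^N$ proves (a).

For $P\in G_n$, Lemma 6.1 applies with $L=L(P)$ at all large times, with $\rho\to\infty$. The number of solitons is eventually $k=\Theta(P)/E_0$. Convergence in $L^{p+1}$ follows by interpolation. This proves (d), with $\gamma=\gamma_P$. ∎

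## 8. There are no odd self-similar profiles

A point on a hyperplane of antisymmetry of $u$ cannot lie in $\mathcal R_0$. By (b), almost all points of such a hyperplane are therefore characteristic. Since this differs from the statement about the bisectrices in [MZ18], we give a direct check by a Pohozaev identity. It does not use the preceding arguments.

**Proposition 8.1.** *No soliton is odd under $z_1\mapsto-z_1$.*

*Proof.* Let $\Phi$ be an odd soliton, and let $X=z_0\partial_{z_1}+z_1\partial_{z_0}$, a Killing field of $\mathbb H$. The difference quotients $\psi_h$ of $\Phi$ along the flow of $X$ belong to $H^1$ and solve $(-\Delta+\mu)\psi_h=q_h\psi_h$. Here $q_h$ is bounded, and $|q_h|\le\alpha^2/2$ outside a fixed ball. On that ball $\psi_h$ is bounded. Multiplying by $\psi_h$ shows that $X\Phi\in L^2$.

The vector field
$$(X\Phi)\nabla\Phi-\Big(\tfrac12|\nabla\Phi|^2+\tfrac\mu2\Phi^2-\tfrac1{p+1}|\Phi|^{p+1}\Big)X$$
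is divergence free. Integrate its divergence over $\{z_1>0\}$ against radial cutoffs tending to $1$. Since $|Xd(o,\cdot)|\le1$, the cutoff errors tend to zero, and we obtain
$$\int_{\{z_1=0\}}z_0|\nabla\Phi|^2=0.$$
Thus $\Phi$ has zero Cauchy data on $\{z_1=0\}$. Unique continuation gives $\Phi=0$, a contradiction. ∎

Finite-energy stationary solutions $w(y)$ correspond to solitons through $\Phi=z_0^{-a}w(z'/z_0)$. So no nonzero such $w$ is odd. The proof of (b) shows that at a non-characteristic point, $v_P$ converges along a subsequence to a single soliton. Consequently, *every* point on a hyperplane of antisymmetry is characteristic. This concerns only the assertion of [MZ18] about the bisectrices, not the construction of four solitons at the origin.

## References

[Al] G. Alberti, A Lusin type theorem for gradients, *J. Funct. Anal.* 100 (1991).

[AM] C. Antonini, F. Merle, Optimal bounds on positive blow-up solutions for a semilinear wave equation, *Int. Math. Res. Not.* (2001).

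[APV] J.-P. Anker, V. Pierfelice, M. Vallarino, The wave equation on hyperbolic spaces, *J. Differential Equations* 252 (2012).

[BS] M. Bhakta, K. Sandeep, Poincaré–Sobolev equations in the hyperbolic space, *Calc. Var. Partial Differential Equations* 44 (2012).

[CF] L. Caffarelli, A. Friedman, The blow-up boundary for nonlinear wave equations, *Trans. Amer. Math. Soc.* 297 (1986).

[CMZ] T. Cazenave, Y. Martel, L. Zhao, Solutions with prescribed local blow-up surface for the nonlinear wave equation, *Adv. Nonlinear Stud.* 19 (2019).

[CN] J. Cheeger, A. Naber, Quantitative stratification and the regularity of harmonic maps and minimal currents, *Comm. Pure Appl. Math.* 66 (2013).

[CR] X. Cabré, X. Ros-Oton, Sobolev and isoperimetric inequalities with monomial weights, *J. Differential Equations* 255 (2013).

[Fe] E. Feireisl, Finite energy travelling waves for nonlinear damped wave equations, *Quart. Appl. Math.* 56 (1998).

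[KL] I. Kadar, W. Li, Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations, arXiv:2602.02715.

[MZ03] F. Merle, H. Zaag, Determination of the blow-up rate for the semilinear wave equation, *Amer. J. Math.* 125 (2003).

[MZ05] F. Merle, H. Zaag, On growth rate near the blowup surface for semilinear wave equations, *Int. Math. Res. Not.* (2005).

[MZ07] F. Merle, H. Zaag, Existence and universality of the blow-up profile for the semilinear wave equation in one space dimension, *J. Funct. Anal.* 253 (2007).

[MZ08] F. Merle, H. Zaag, Openness of the set of non-characteristic points and regularity of the blow-up curve for the 1D semilinear wave equation, *Comm. Math. Phys.* 282 (2008).

[MZ11] F. Merle, H. Zaag, Blow-up behavior outside the origin for a semilinear wave equation in the radial case, *Bull. Sci. Math.* 135 (2011).

[MZ12a] F. Merle, H. Zaag, Existence and classification of characteristic points at blow-up for a semilinear wave equation in one space dimension, *Amer. J. Math.* 134 (2012).

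[MZ12b] F. Merle, H. Zaag, Isolatedness of characteristic points at blowup for a 1-dimensional semilinear wave equation, *Duke Math. J.* 161 (2012); arXiv:1010.0618.

[MZ15] F. Merle, H. Zaag, On the stability of the notion of non-characteristic point and blow-up profile for semilinear wave equations, *Comm. Math. Phys.* 333 (2015).

[MZ16] F. Merle, H. Zaag, Dynamics near explicit stationary solutions in similarity variables for solutions of a semilinear wave equation in higher dimensions, *Trans. Amer. Math. Soc.* 368 (2016).

[MZ18] F. Merle, H. Zaag, Blowup solutions to the semilinear wave equation with a stylized pyramid as a blowup surface, *Comm. Pure Appl. Math.* 71 (2018).

[Si] L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, *Ann. of Math.* 118 (1983).

[SS] R. Shen, G. Staffilani, A semi-linear shifted wave equation on the hyperbolic spaces with application on a quintic wave equation on $\mathbb R^2$, arXiv:1402.3879.

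[Ve] J. J. L. Velázquez, Estimates on the $(n-1)$-dimensional Hausdorff measure of the blow-up set for a semilinear heat equation, *Indiana Univ. Math. J.* 42 (1993).

[Za] H. Zaag, Soliton resolution at blow-up for the subconformal nonlinear wave equation, arXiv:2609.17245.
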